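\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

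\title{A Variety with Points over Every Number Field except $\Q$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Statement of results}

We construct varieties over number fields for which the existence of a point over a finite extension depends only on the degree of that extension.

\begin{theorem*}
Let $K$ be a number field and $\Sigma$ a non-empty set of positive integers closed under addition. There is a smooth, projective, geometrically unirational variety $X/K$ such that, for every finite extension $L/K$,
\[ X(L) \neq \emptyset \iff [L:K] \in \Sigma. \]
If $[L:K] \in \Sigma$, the closed points with residue field $L$ are Zariski dense in $X$.
\end{theorem*}

Taking $K = \Q$ and $\Sigma = \{2, 3, 4, \dotsc\}$, and passing to an affine open subset, gives:

\begin{corollary*}
There is a finite system of polynomial equations with integer coefficients which has no solution in $\Q$, but has a solution in every other number field.
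\end{corollary*}

Our main application is to a conjecture of Mazur and Rubin. They say that a finite extension $L/K$ \emph{belongs to} a variety $V/K$ if $L$ is the residue field of a closed point of $V$. If $V$ contains a curve isomorphic over $K$ to an open subset of $\PP^1$, then every finite extension belongs to $V$. In \cite[\S 1.2]{MR} they conjecture the converse, and they prove it for irreducible curves \cite[Theorem 1.8]{MR}. The conjecture is false over every number field:

\begin{corollary*}
For every number field $K$ there is a smooth, projective, geometrically integral variety $V/K$ which has exactly one $K$-point, and to which every finite extension of $K$ belongs.
\end{corollary*}

In fact any finite set of extensions can be prescribed as the set of those which do not belong to $V$; see Corollary \ref{cor:MR}. Our examples have large dimension and contain rational curves over $\overline K$. They therefore leave open the weaker conjecture in which the rational curve is only required to exist over $\overline K$.

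The theorem also determines which conditions on the degree can be expressed by polynomial equations.

\begin{corollary*}
Let $\Sigma$ be any set of positive integers. There is an existential sentence in the language of rings, with parameters from $K$, which holds in a finite extension $L/K$ exactly when $[L:K] \in \Sigma$, if and only if $\Sigma$ is a finite union of sets closed under addition.
\end{corollary*}

The closest earlier result that we know is due to Dittmann \cite[Section 4]{Dit}. For a global field $K$ and each $n>1$, he gives an existential sentence, in a language with a predicate for $K$, which fails in $K$ and holds in all extensions of degree $n$. That sentence depends on $n$, and its correctness rests on the classification of finite simple groups. For number fields, the case $\Sigma = \{2,3,\dotsc\}$ of the theorem gives one sentence for all $n$, with neither the predicate nor the classification. The recent diophantine definitions of $\Z$ in number fields \cite{PV, H10} are stated for one field at a time, and we do not use them.

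The varieties $X$ lack points because of a Brauer--Manin obstruction. The behaviour of such obstructions under finite extensions is studied in \cite[Section 3]{CV} and surveyed in \cite{Vir}. An obstruction coming from algebraic classes always survives in infinitely many extensions (Remark \ref{rem:algebraic}), so the first corollary needs a transcendental one. Obstructions of that kind were first constructed by Harari \cite{Har}.

Here is the idea in its simplest form. Fix a finite place $v$ of $K$. Ask for a central simple algebra of degree $3$ over $L$ which is split at all places not above $v$, and non-split at all places $w \mid v$ with $L_w = K_v$. For $L = K$ the reciprocity law forbids this. If $L$ has several places above $v$, we can give them invariants $\pm 1/3$ with sum zero. If $L \neq K$ has only one, the matrix algebra will do. Most of the paper is spent on expressing conditions like these by equations which do not depend on $L$.

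\section{Preliminaries on families of algebras}

Throughout, $K$ is a number field and all fields of characteristic zero contain $K$. A variety is a separated scheme of finite type over a field, which is $K$ unless stated otherwise. A set of $L$-points of $Y$ is called Zariski dense if it is dense in $Y_L$. We often use weak approximation in the following form: for finitely many places $w$ of a number field $L$, a non-empty open subset of $\prod_w L_w^a$ meets $L^a$ in a Zariski dense set.

We need three standard facts on central simple algebras; see \cite[Chapters 13, 17 and 18]{Pie}, and \cite{CTS} for Azumaya algebras and Brauer groups of schemes.

\begin{enumerate}
\item[(B1)] A field extension of degree $n$ which splits a central simple algebra of degree $n$ embeds into it.
\item[(B2)] Let $E$ be a non-archimedean local field with uniformiser $\varpi$. Central simple $E$-algebras of degree $n$ are classified by their invariant in $\frac1n\Z/\Z$. They are the cyclic algebras $(E'/E, \sigma, \varpi^j)$ with $0 \leq j < n$, where $E'/E$ is unramified of degree $n$ with Frobenius $\sigma$. A finite extension of $E$ multiplies invariants by its degree. The Brauer group of the valuation ring $\cO_E$ is zero.
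\item[(B3)] For a number field $L$, the local invariants give an exact sequence
\[ 0 \to \Br(L) \to \bigoplus_w \Br(L_w) \to \Q/\Z \to 0, \]
and every class in $\Br(L)$ killed by $n$ contains an algebra of degree $n$.
\end{enumerate}

Call a finite place of $K$ \emph{principal} if its prime ideal is principal. There are infinitely many such places. We fix a principal place $v$ and a generator $\pi$ of its prime ideal, so that $\pi$ is a uniformiser at $v$ and a unit at all other finite places. Algebraic extensions of $K_v$ always carry the absolute value extending that of $K_v$.

Let $n \geq 2$, and let $A$ be an associative unital algebra with a basis of $n^2$ elements over a commutative ring. Write $\delta$ for the determinant, in the induced bases, of the natural map $A \otimes A^{\mathrm{op}} \to \operatorname{End}(A)$. Its matrix has size $n^4$, with entries quadratic in the structure constants. The algebra is Azumaya if and only if $\delta$ is a unit. In that case, the \emph{table} of $A$ in the given basis is the tuple consisting of the structure constants, the coordinates of $1$, and $\delta^{-1}$.

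Tables form a closed subvariety $C_n$ of an affine space over $K$, which we give its reduced structure. Over $\overline K$ it is a single orbit of $\GL_{n^2}$, acting by change of basis. Hence $C_n$ is smooth and geometrically integral. By an \emph{algebra of degree $n$ on} a variety $Y$ we mean a morphism $\cA \colon Y \to C_n$. It gives an Azumaya algebra on $Y$, whose fibre at a point $y$ we write as $\cA_y$.

It is important that the bound in the next lemma does not depend on $E$.

\begin{lemma}\label{lem:bounded}
Let $E/K_v$ be a finite extension. Every central simple $E$-algebra of degree $n$ has a table all of whose entries have absolute value at most $|\pi|^{-2n^5}$.
\end{lemma}

\begin{proof}
In the notation of (B2), and with an indeterminate $b$, consider the $\cO_E[b]$-algebra
\[ \bigoplus_{i=0}^{n-1} \cO_{E'}[b]\, \eta^i, \qquad \eta^n = b, \quad \eta x = \sigma(x) \eta \text{ for } x \in \cO_{E'}. \]
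Use the basis formed by the products of the $\eta^i$ with an $\cO_E$-basis of $\cO_{E'}$. The structure constants and the coordinates of $1$ lie in $\cO_E[b]$ and have degree at most $1$. Thus $\delta \in \cO_E[b]$ has degree at most $2n^4$.

Giving $b$ a non-zero value, either in $\overline E$ or in the residue field of $E$, yields a central simple algebra. Therefore $\delta = \varepsilon b^k$ with $\varepsilon \in \cO_E^\times$ and $k \leq 2n^4$. Now put $b = \varpi^j$. All entries of the table other than $\delta^{-1}$ are integral, and $|\delta^{-1}| = |\varpi|^{-jk} \leq |\pi|^{-2n^5}$ because $|\varpi| \geq |\pi|$.
\end{proof}

\begin{definition}
A \emph{fibration} is a smooth surjective morphism $Y' \to Y$ of affine varieties with geometrically integral fibres. For a field $F$, a point $y \in Y(F)$ \emph{lifts} if the fibre $Y'_y$ has an $F$-point. It \emph{lifts densely} if $Y'_y(F)$ is Zariski dense in $Y'_y$.
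\end{definition}

Fibrations are stable under composition and fibre products. If $Y$ is smooth and geometrically integral, then so is $Y'$. If a Zariski dense subset of $Y(F)$ lifts densely, then $Y'(F)$ is Zariski dense, since smooth morphisms are open.

The following proposition is a variant of a method of Poonen \cite{Poo1} for quaternion algebras, which Dittmann \cite[Section 2]{Dit} extended to algebras of prime degree; see also \cite{Eis}. They use traces of elements of norm one. We use a family of trinomials instead, which works in every degree. The passage from local to global through (B1) is the same as in \cite{Eis, Dit}.

\begin{proposition}\label{prop:W}
Let $\cA, \cA'$ be algebras of degree $n \geq 2$ on an affine variety $Y$, and let $h$ be a regular function on $Y$. There is a fibration $W(\cA, \cA', h) \to Y$ with the following properties.
\begin{enumerate}
\item Suppose that $y \in Y(E)$ lifts and that $\cA_y$ and $\cA'_y$ are both non-split. If $E$ is a complete discretely valued field, then $h(y) \in \cO_E$. If $E = \R$, then $h(y) > 0$.
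\item Let $L$ be a number field and $y \in Y(L)$. Suppose that $\cA_y$ and $\cA'_y$ are split at all real places, and that $h(y)$ lies in the square of the maximal ideal at every finite place where both are non-split. Then $y$ lifts densely.
\item If $y \in Y(F)$ and both $\cA_y$ and $\cA'_y$ are split, then the fibre over $y$ is unirational over $F$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put
\[ f_t(\xi) = \xi^n + t\xi + t. \]
This polynomial is irreducible over $K(t)$ by Eisenstein's criterion, so it is separable for all but finitely many values of $t$. It is inseparable for $t = 0$. Let $Y^\circ \subseteq Y \times \A^1$ be the open set of pairs $(y,t)$ for which $f_t$ and $f_{h(y)-t}$ are separable. Let $W = W(\cA, \cA', h)$ be the variety of tuples $(y,t,x,x')$ where $(y,t) \in Y^\circ$, and $x \in \cA_y$ and $x' \in \cA'_y$ have reduced characteristic polynomials $f_t$ and $f_{h(y)-t}$ respectively.

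The map sending a matrix to its characteristic polynomial is smooth over the locus of separable polynomials, and its geometric fibres there are single conjugacy classes. Azumaya algebras are matrix algebras locally for the \'etale topology, so $W \to Y^\circ$ is a fibration. Hence so is $W \to Y$. In the situation of (3), conjugating companion matrices gives a dominant map $\GL_n \times \GL_n \times Y^\circ_y \to W_y$.

For (1), let $(y,t,x,x') \in W(E)$. If $f_t$ had a root $\lambda \in E$, this root would be simple. The right ideal $\{a \in \cA_y : (x - \lambda)a = 0\}$ would then have dimension $n$, and $\cA_y$ would be split. So $f_t$ has no root in $E$. Suppose $E$ is complete and discretely valued. If $t \notin \cO_E$, then $t^{-1} f_t$ has integral coefficients and reduces to $\xi + 1$, so it has a root by Hensel's lemma. Hence $t \in \cO_E$. Likewise $h(y) - t \in \cO_E$, and so $h(y) \in \cO_E$. If $E = \R$, then $f_t$ has a root whenever $t = f_t(0) \leq 0$. Hence $t > 0$, and likewise $h(y) - t > 0$.

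For (2), we look for $t \in L$ such that $t$ is a uniformiser at every place where $\cA_y$ is non-split, and $h(y) - t$ is a uniformiser at every place where $\cA'_y$ is non-split. At places where both are non-split, the two requirements are equivalent by the hypothesis on $h(y)$. Weak approximation therefore gives infinitely many such $t$ with $(y,t) \in Y^\circ$.

Fix one of them. If $\cA_y$ is split, it contains the companion matrix of $f_t$. Otherwise $\cA_y$ is non-split at some place, and $f_t$ is an Eisenstein polynomial at every such place. Then $L[\xi]/(f_t)$ is a field of degree $n$, which splits $\cA_y$ by (B2) and (B3), and so embeds into it by (B1). In both cases we obtain $x \in \cA_y$ with reduced characteristic polynomial $f_t$. We obtain $x'$ in the same way. The conjugates of $(x,x')$ by units of the two algebras are Zariski dense in the fibre of $W$ over $(y,t)$. Since there are infinitely many $t$, the point $y$ lifts densely.
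\end{proof}

\subsection{Splitting away from one place}

We now apply Proposition \ref{prop:W} to the entries of the algebra's own table. A step of this kind appears in \cite[Section 4]{Dit}, where the parameter of a cyclic algebra is required to be a unit wherever that algebra is non-split.

\begin{proposition}\label{prop:N}
Let $\cA$ be an algebra of degree $n \geq 2$ on an affine variety $Y$. There is a fibration $N_v(\cA) \to Y$ with the following properties.
\begin{enumerate}
\item Suppose that $y \in Y(E)$ lifts. If $E$ is a complete discretely valued field in which $\pi$ is a unit, then the class of $\cA_y$ comes from $\Br(\cO_E)$. If $E$ is the completion of a number field at any place not above $v$, then $\cA_y$ is split.
\item If $L$ is a number field, $y \in Y(L)$, and $\cA_y$ is split at all places not above $v$, then $y$ lifts densely.
\item If $y \in Y(F)$ and $\cA_y$ is split, then the fibre over $y$ is unirational over $F$.
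\end{enumerate}
\end{proposition}

\begin{proof}
Regard $P = Y \times \GL_{n^2}$ as the variety of points $y$ together with a basis of $\cA_y$. The entries of the table in that basis are regular functions $c_1, \dotsc, c_s$ on $P$. Put $m = 2n^5 + 2$. Let $N_v(\cA)$ be the fibre product over $P$ of the varieties $W(\cA, \cA, h)$ for
\[ h = 0,\ \pi^m c_1,\ \dotsc,\ \pi^m c_s. \]
Property (3) follows from Proposition \ref{prop:W}(3).

For (1), we may assume that $\cA_y$ is non-split. The factor with $h = 0$ shows that $E \neq \R$. If $E$ is complete and discretely valued and $\pi$ is a unit, the other factors show that all $c_i$ take values in $\cO_E$. These values form the table of an Azumaya algebra over $\cO_E$ with generic fibre $\cA_y$. This proves the first assertion, and the second follows by (B2).

For (2), consider the bases of $\cA_y$ for which $|\pi^m c_i| \leq |\pi|^2$ for all $i$ at all places above $v$. They are Zariski dense in $\GL_{n^2}$, by Lemma \ref{lem:bounded} and weak approximation. Each gives a point of $P(L)$ which lifts densely, by Proposition \ref{prop:W}(2).
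\end{proof}

Of course $N_{v'}(\cA)$ is defined in the same way for any other principal place $v'$.

\section{An interlude on local fields}\label{sec:local}

In this section, fix a prime $\ell$ and a set $\Sigma$ of positive integers which is closed under addition and contains every integer $m \geq \ell$. We attach a set of permitted invariants to each finite extension of $K_v$, and show in Proposition \ref{prop:H} how to enforce this choice by integrality conditions.

For a subset $I$ of an abelian group and $m \geq 1$, write $I_m$ for the set of sums of $m$ elements of $I$, with repetitions allowed.

\begin{lemma}\label{lem:sumset}
There are $r \geq 1$ and $I \subseteq (\frac1\ell\Z/\Z)^r$ such that $0 \in I_m$ if and only if $m \in \Sigma$.
\end{lemma}

\begin{proof}
Let $n_1, \dotsc, n_k$ be the elements of $\Sigma$ smaller than $2\ell$. They include $\ell$ and generate $\Sigma$ under addition. Identify the non-zero vector space
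\[ \bigoplus_{j=1}^k \F_\ell^{\,n_j} / \langle (1, \dotsc, 1) \rangle \]
with $(\frac1\ell\Z/\Z)^r$, and let $I$ consist of the images $e_{ji}$ of the standard basis vectors. Since $\sum_i e_{ji} = 0$ for each $j$, we have $0 \in I_m$ for all $m \in \Sigma$.

Conversely, suppose that $\sum a_{ji} e_{ji} = 0$ with integers $a_{ji} \geq 0$ of sum $m \geq 1$. For each $j$, all $a_{ji}$ have the same least non-negative residue $b_j$ modulo $\ell$. Thus $m$ is the sum of $\sum_j b_j n_j$ and a non-negative multiple of $\ell$, so $m \in \Sigma$.
\end{proof}

Fix such $r$ and $I$, and put $I(E) = I_{[E:K_v]}$ for a finite extension $E/K_v$. Then
\begin{equation}\label{eq:functorial}
[E':E] \, \beta \in I(E') \quad \text{whenever } E \subseteq E' \text{ and } \beta \in I(E).
\end{equation}

We next separate the extensions of small degree from those of very large degree. The function used for this is the reciprocal of a version of Kochen's operator \cite{Koc}. Kochen's operator is also combined with central simple algebras, uniformly over number fields, in \cite{ADF}. Let $q$ be the size of the residue field at $v$, and put
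\[ Q = q^{\ell!}, \qquad \wp(z) = z^Q - z, \qquad \rho(z) = \pi \big( \wp(z) - \wp(z)^{-1} \big)^\ell. \]
Then $\rho$ is a regular function on the open set $T \subseteq \A^1$ where $\wp \neq 0$.

\begin{lemma}\label{lem:kochen}
Let $E/K_v$ be a finite extension.
\begin{enumerate}
\item If $[E:K_v] < \ell$, then $|\rho(z)| \geq 1$ for all $z \in T(E)$.
\item If $[E:K_v] \geq 2\ell \cdot \ell!$, then $|\rho(z)| \leq |\pi|^{1/2}$ for some $z \in T(E) \cap \cO_E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $e$ be the ramification index and $f$ the residue degree of $E/K_v$. In case (1), $f$ divides $\ell!$. So $|\wp(z)| < 1$ if $z$ is integral, and $|\wp(z)| > 1$ if it is not. Either way $|\wp(z) - \wp(z)^{-1}| \geq |\pi|^{-1/e}$, and the claim follows from $e < \ell$.

In case (2), either $f > \ell!$ or $e \geq 2\ell$. If $f > \ell!$, the residue field has more than $Q$ elements. Then $\wp(z)$ is a unit for some $z \in \cO_E$, and $|\rho(z)| \leq |\pi|$. If $e \geq 2\ell$, a uniformiser $z$ satisfies $|\rho(z)| = |\pi|^{1 - \ell/e} \leq |\pi|^{1/2}$.
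\end{proof}

Let $Y = C_\ell^r \times T$, and let $\cA_1, \dotsc, \cA_r$ be the algebras on $Y$ given by the first $r$ projections. For a finite extension $E/K_v$ and $y \in Y(E)$, write $\inv_E(y) \in (\frac1\ell\Z/\Z)^r$ for the tuple of invariants of the algebras $\cA_{j,y}$.

\begin{proposition}\label{prop:H}
There is a finite set $\cH$ of regular functions on $Y$, defined over $K$, such that the following hold for every finite extension $E/K_v$.
\begin{enumerate}
\item If $[E:K_v] < \ell$, and $y \in Y(E)$ satisfies $|h(y)| \leq 1$ for all $h \in \cH$, then $\inv_E(y) \in I(E)$.
\item For every $\beta \in I(E)$ there is $y \in Y(E)$ with $\inv_E(y) = \beta$ and $|h(y)| \leq |\pi|^2$ for all $h \in \cH$.
\end{enumerate}
\end{proposition}

\begin{proof}
We work inside a fixed algebraic closure $\overline{K_v}$, which has only finitely many subextensions of each finite degree. The variety $Y^+ = C_\ell^r \times \A^1$ is closed in an affine space with coordinates $y_1, \dotsc, y_a$, the last of which is $z$. Put $\|y\| = \max_i |y_i|$ and $b = |\pi|^{-2\ell^5}$. The map $\inv_E$ is defined on all of $Y^+(E)$, and it is locally constant there.

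By (B2) and Lemma \ref{lem:bounded}, for every $E$, every $\beta \in I(E)$ and every $z \in T(E) \cap \cO_E$, there is a point $y \in Y(E)$ with last coordinate $z$ such that
\begin{equation}\label{eq:choice}
\inv_E(y) = \beta, \qquad \|y\| \leq b.
\end{equation}
For each $E$ with $[E:K_v] < 2\ell \cdot \ell!$ and each $\beta \in I(E)$, choose such a point $y_{E,\beta}$ whose last coordinate generates $E$ over $K_v$. Let $\Pi$ be the finite set of these points and their conjugates over $K_v$.

Now consider
\[ \Omega = \bigcup_{[E':K_v] < \ell} \big\{ y \in Y^+(E') : \|y\| \leq b|\pi|^{-2},\ \inv_{E'}(y) \notin I(E') \big\}. \]
This is a finite union of compact sets, and it is stable under $\Gal(\overline{K_v}/K_v)$. It does not meet $\Pi$. Indeed, if $y_{E,\beta} \in Y^+(E')$, then $E \subseteq E'$ by the choice of the last coordinate, so $\inv_{E'}(y_{E,\beta}) = [E':E]\beta \in I(E')$ by \eqref{eq:functorial}.

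Choose $g_1, \dotsc, g_s \in K_v[y_1, \dotsc, y_a]$ whose common zero set over $\overline{K_v}$ is $\Pi$. Since $\Omega$ is compact, we can multiply them by a constant so that
\begin{equation}\label{eq:large}
\max_j |g_j(y)| > 1 \quad \text{for all } y \in \Omega.
\end{equation}
Next choose an integer $k \geq 1$ so large that, for all $j$,
\begin{equation}\label{eq:small}
|g_j(y)| \, |\pi|^{k/2} \leq |\pi|^2 \quad \text{for all } y \in \overline{K_v}^{\,a} \text{ with } \|y\| \leq b.
\end{equation}
As the $g_j$ vanish on $\Pi$, we also have
\begin{equation}\label{eq:anchor}
|g_j(y) \rho(z)^k| \leq |\pi|^2 \quad \text{for all } y \in \Pi,
\end{equation}
where $z$ is the last coordinate of $y$. These three conditions concern bounded sets of points, so they survive a small change in the coefficients of the $g_j$. We may therefore assume that they hold with $g_j \in K[y_1, \dotsc, y_a]$. Put
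\[ \cH = \{ \pi^{2\ell^5+2} y_i : 1 \leq i \leq a \} \cup \{ g_j \rho^k : 1 \leq j \leq s \}. \]

For $y$ as in (1), we have $\|y\| \leq b|\pi|^{-2}$, and $|g_j(y)| \leq 1$ for all $j$ by Lemma \ref{lem:kochen}(1). So $y \notin \Omega$ by \eqref{eq:large}, and hence $\inv_E(y) \in I(E)$.

For (2), if $[E:K_v] < 2\ell \cdot \ell!$, take $y = y_{E,\beta}$ and use \eqref{eq:anchor}. Otherwise take $z$ as in Lemma \ref{lem:kochen}(2) and $y$ as in \eqref{eq:choice}, and use \eqref{eq:small}.
\end{proof}

\section{Two criteria for the degree of an extension}

We now treat the two cases of the theorem from which the general case follows: the multiples of a given integer, and the sets $\Sigma$ of Section \ref{sec:local}. In each case we first construct an affine variety $U$. By Hironaka's theorem it has a smooth projective compactification. The next lemma applies the reciprocity law to all points of the compactification, including those on the boundary.

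\begin{lemma}\label{lem:reciprocity}
Let $\cA_1, \dotsc, \cA_r$ be algebras on a smooth, geometrically integral affine variety $Y$. Let $U \to Y$ be a fibration which factors through each $N_v(\cA_j)$, and let $X$ be a smooth projective compactification of $U$. Suppose that $X(L) \neq \emptyset$ for a finite extension $L/K$. Then there are points $y_w \in Y(L_w)$ for $w \mid v$, each lifting to $U(L_w)$, such that
\[ \sum_{w \mid v} \inv(\cA_{j,y_w}) = 0 \quad \text{for all } j. \]
\end{lemma}

\begin{proof}
Let $\alpha_j \in \Br(U)$ be the class of the pullback of $\cA_j$. Let $E$ be the completion of $K(X)$ along a prime divisor of $X$. The constant $\pi$ is a unit in $\cO_E$, and the generic point of $U$ gives a point of $U(E)$. By Proposition \ref{prop:N}(1), the image of $\alpha_j$ in $\Br(E)$ comes from $\Br(\cO_E)$. Thus all residues of $\alpha_j$ on $X$ vanish. By purity for the Brauer group \cite[\S 3.7]{CTS}, this means that $\alpha_j \in \Br(X)$.

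Let $x \in X(L)$ and let $w$ be any place of $L$. Since $X$ is smooth and geometrically integral, $U(L_w)$ is dense in $X(L_w)$. Evaluation of Brauer classes is locally constant on $X(L_w)$, so there is $u_w \in U(L_w)$ with $\alpha_j(u_w) = \alpha_j(x)$ in $\Br(L_w)$ for all $j$. Let $y_w$ be the image of $u_w$. For $w \nmid v$ these classes vanish by Proposition \ref{prop:N}(1). Now apply (B3) to $\alpha_j(x) \in \Br(L)$.
\end{proof}

\begin{definition}
A variety $X/K$ \emph{detects} a set $\Sigma$ of positive integers if it is smooth, projective and geometrically unirational, and if for every finite extension $L/K$ the set $X(L)$ is Zariski dense when $[L:K] \in \Sigma$ and empty otherwise.
\end{definition}

The first construction compares two algebras whose classes differ by a fixed class with two non-zero invariants. Such pairs are used for another purpose in \cite{Hu}.

\begin{proposition}\label{prop:multiples}
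For every $d \geq 1$, some variety detects the set of positive multiples of $d$.
\end{proposition}

\begin{proof}
For $d = 1$ take $\PP^1$, so assume $d \geq 2$. Choose a principal place $v' \neq v$. Let $D/K$ be a central simple algebra of degree $d$ with invariant $1/d$ at $v$, invariant $-1/d$ at $v'$, and invariant $0$ elsewhere. Let $\cA$ be the algebra on $C_d$ given by the identity map, and put
\[ U = N_v(\cA) \times_{C_d} N_{v'}(\cA^{\mathrm{op}} \otimes D). \]
Let $X$ be a smooth projective compactification of $U$.

Let $F$ be the function field of $\GL_{d^2}$ over $\overline K$. The table of the matrix algebra in a generic basis is a point of $C_d(F)$ lying over the generic point of $(C_d)_{\overline K}$. At this point both algebras are split, so the fibre of $U$ is unirational over $F$ by Proposition \ref{prop:N}(3). Since $F/\overline K$ is purely transcendental, $X$ is geometrically unirational.

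Suppose $X(L) \neq \emptyset$, and take points $y_w$ as in Lemma \ref{lem:reciprocity}, applied to $\cA$ alone. A place $w \mid v$ does not lie above $v'$, so $\cA_{y_w}^{\mathrm{op}} \otimes D$ is split by Proposition \ref{prop:N}(1). Hence $\inv(\cA_{y_w}) = [L_w:K_v]/d$. Summing over $w \mid v$ gives $[L:K]/d = 0$ in $\Q/\Z$.

Conversely, suppose that $d$ divides $[L:K]$. By (B3) there is a central simple algebra $A/L$ of degree $d$ with invariant $[L_w:K_v]/d$ at each $w \mid v$ and invariant $0$ elsewhere. Then $A^{\mathrm{op}} \otimes D$ is split at all places not above $v'$. The tables of $A$ in its various bases form a Zariski dense subset of $C_d(L)$, and each lifts densely to $U$ by Proposition \ref{prop:N}(2). So $X(L)$ is Zariski dense.
\end{proof}

\begin{proposition}\label{prop:cofinite}
Let $\Sigma$ be a set of positive integers which is closed under addition and contains all sufficiently large integers. Then some variety detects $\Sigma$.
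\end{proposition}

\begin{proof}
Choose a prime $\ell$ such that $\Sigma$ contains all $m \geq \ell$. Take $I$, $Y$, $\cA_1, \dotsc, \cA_r$ and $\cH$ as in Section \ref{sec:local}. Choose distinct finite places $v', v'' \neq v$. By (B3) there are central simple algebras $D', D''$ of degree $\ell$ over $K$ such that $D'$ is non-split exactly at $v$ and $v'$, and $D''$ exactly at $v$ and $v''$. Regard them as constant algebras on $Y$.

Let $U$ be the fibre product over $Y$ of the varieties
\[ N_v(\cA_j) \quad (1 \leq j \leq r) \qquad \text{and} \qquad W(D', D'', h) \quad (h \in \cH), \]
and let $X$ be a smooth projective compactification. As in the previous proof, the function field $F$ of $\GL_{\ell^2}^r \times T$ over $\overline K$ gives a point of $Y(F)$ over the generic point of $Y_{\overline K}$ at which all our algebras are split. So $X$ is geometrically unirational, by Propositions \ref{prop:W}(3) and \ref{prop:N}(3).

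Suppose that $[L:K] \notin \Sigma$ but $X(L) \neq \emptyset$. Take points $y_w$ as in Lemma \ref{lem:reciprocity}. For each $w \mid v$ we have $[L_w:K_v] \leq [L:K] < \ell$, so $D'$ and $D''$ remain non-split over $L_w$. By Proposition \ref{prop:W}(1), $|h(y_w)| \leq 1$ for all $h \in \cH$. Hence $\inv_{L_w}(y_w) \in I(L_w)$ by Proposition \ref{prop:H}(1). The local degrees add up to $[L:K]$, so
\[ 0 = \sum_{w \mid v} \inv_{L_w}(y_w) \in \sum_{w \mid v} I(L_w) = I_{[L:K]}. \]
This contradicts Lemma \ref{lem:sumset}.

Now suppose that $[L:K] \in \Sigma$. Then $0 \in I_{[L:K]}$, so we can choose $\beta_w \in I(L_w)$ for $w \mid v$ with sum zero. By (B3) there are central simple algebras $A_1, \dotsc, A_r$ of degree $\ell$ over $L$ whose tuple of invariants is $\beta_w$ at each $w \mid v$, and zero at all other places.

For each $w \mid v$, Proposition \ref{prop:H}(2) gives $y_w \in Y(L_w)$ with invariant $\beta_w$ and with $|h(y_w)| \leq |\pi|^2$ for all $h \in \cH$. By (B2), the point $y_w$ consists of the tables of the $A_j \otimes L_w$ in suitable bases, together with an element of $T(L_w)$. Apply weak approximation to these bases and elements. We obtain a Zariski dense set of points $y \in Y(L)$ such that $\cA_{j,y} \cong A_j$ for all $j$, and $|h(y)| \leq |\pi|^2$ for all $h \in \cH$ at all places above $v$.

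Such a point lifts densely to each $N_v(\cA_j)$ by Proposition \ref{prop:N}(2). It also lifts densely to each $W(D', D'', h)$ by Proposition \ref{prop:W}(2), because a place of $L$ at which both $D'$ and $D''$ are non-split lies above $v$. Hence it lifts densely to $U$, and $X(L)$ is Zariski dense.
\end{proof}

\begin{remark}\label{rem:algebraic}
Algebraic Brauer classes could not have been used for $\Sigma = \{2,3,\dotsc\}$. Let $X$ be smooth, projective and geometrically integral. Suppose that $\alpha_1, \dotsc, \alpha_r \in \Br(X)$ vanish over a finite extension $M/K$, and that no adelic point of $X$ is orthogonal to all of them. Choose a finite set $S$ of places, including the archimedean ones, such that $X$ has local points outside $S$ and the $\alpha_j$ extend to a projective model over the $S$-integers.

For each $k \geq 1$, weak approximation and Krasner's lemma give a number field $L$ with $L \otimes K_u \cong (K \times M^k) \otimes K_u$ for all $u \in S$. At an $L$-point of $X$, the $\alpha_j$ would have invariant zero at all places not above $S$, and at all places coming from the factors $M$. By reciprocity, the remaining places would give points in $X(K_u)$, for $u \in S$, which extend to an adelic point orthogonal to the $\alpha_j$. So $X(L) = \emptyset$ for infinitely many $L$.
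\end{remark}

\section{Proof of the main results}

\begin{theorem}\label{thm:main}
Let $\Sigma$ be a non-empty set of positive integers closed under addition. There is a variety $X/K$ which detects $\Sigma$, and on which the closed points with residue field $L$ are Zariski dense whenever $[L:K] \in \Sigma$.
\end{theorem}

\begin{proof}
Let $d$ be the greatest common divisor of $\Sigma$. For some $m_0$, the set $\Sigma$ contains all multiples of $d$ which are at least $m_0$. The set $\Sigma' = \Sigma \cup \{m : m \geq m_0\}$ is closed under addition, and $\Sigma = d\Z \cap \Sigma'$. Let $X_1$ detect the multiples of $d$ and let $X_2$ detect $\Sigma'$, by Propositions \ref{prop:multiples} and \ref{prop:cofinite}. Then $X = X_1 \times X_2 \times \PP^1$ detects $\Sigma$.

If $[L:K] \in \Sigma$, consider the points $(x_1, x_2, \theta) \in X(L)$ where $\theta$ is one of the infinitely many primitive elements of $L/K$. They are Zariski dense and have residue field $L$.
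\end{proof}

To contradict the conjecture of Mazur and Rubin, we still have to add a rational point without adding infinitely many. We do this by pulling back a pencil to a curve with finitely many points, a device used by Poonen in \cite{Poo2}.

\begin{corollary}\label{cor:MR}
Let $M/K$ be a finite Galois extension, and let $\cE$ be any set of isomorphism classes of extensions of $K$ which embed into $M$. There is a smooth, projective, geometrically integral variety $V/K$ such that $V(M)$ is finite, and a finite extension of $K$ belongs to $V$ if and only if it is not in $\cE$.

For $M = K$ and $\cE = \emptyset$, we can take $V$ to have exactly one $K$-point. Then every finite extension belongs to $V$, but $V$ contains no curve isomorphic over $K$ to an open subset of $\PP^1$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:main} over $M$ with $\Sigma = \{2, 3, \dotsc\}$, and let $R$ be the Weil restriction to $K$ of the resulting variety $X$. Then $R$ is projective and $R(L) = X(L \otimes_K M)$. So $R(L)$ is empty exactly when some factor of $L \otimes_K M$ has degree $1$ over $M$, that is, exactly when $L$ embeds into $M$.

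Let $L_1, \dotsc, L_t$ represent the isomorphism classes of subextensions of $M/K$ which are not in $\cE$. Embed
\[ Z = (R \times \PP^1) \sqcup \Spec L_1 \sqcup \dotsb \sqcup \Spec L_t \]
as a closed subvariety of some $\PP^N$ with $N \geq 2$, cut out by forms $f_1, \dotsc, f_k$ of a common degree. The set $Z(M)$ is finite, and comes entirely from the $\Spec L_i$.

We need a supply of forms without zeros. If $e \geq s$, then the forms over $K$ of degree $e$ in $s$ variables which have no non-trivial zero over $M$ are Zariski dense among all such forms. To see this, choose a finite place $u$ of $K$ which splits completely in $M$. Having no non-trivial zero over $K_u$ is an open condition on a form over $K_u$. It holds for the norm form of an extension of degree $e$, restricted to a subspace of dimension $s$. Weak approximation gives the claim.

Choose such a form $\Phi$ in $k$ variables, of degree at least $\max(k, N+1, \dim R)$. Put $F = \Phi(f_1, \dotsc, f_k)$ and $e = \deg F$. The zeros of $F$ in $\PP^N(M)$ are exactly the points of $Z(M)$. Next choose a form $G$ of degree $e$ on $\PP^N$, defined over $K$, such that
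\begin{enumerate}
\item $G$ has no zero in $\PP^N(M)$;
\item $G$ is not proportional to $F$ and defines a smooth hypersurface;
\item $G$ does not vanish identically on any curve $\{x\} \times \PP^1$ with $x \in R(\overline K)$.
\end{enumerate}
This is possible because (1) holds on a Zariski dense set, while (2) and (3) hold for a general form. For (3), note that vanishing on a given curve imposes at least $e + 1 > \dim R$ independent linear conditions.

Let $C/K$ be a smooth, projective, geometrically integral curve of genus at least $2$ with a $K$-point $c_0$. By Faltings' theorem $C(M)$ is finite. Choose $a \in K(C)$ with a simple zero at $c_0$ and a pole at every other point of $C(M)$. Let $H \subseteq \PP^N \times C$ be the hypersurface
\[ F + aG = 0, \]
that is, the pullback along $a \colon C \to \PP^1$ of the pencil spanned by $F$ and $G$. By (2), it contains no fibre $\PP^N \times \{c\}$, and its generic fibre over $C$ is a smooth hypersurface of positive dimension. Hence $H$ is geometrically integral.

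The fibre of $H$ over $c_0$ is $\{F = 0\}$, and its fibres over the other points of $C(M)$ are $\{G = 0\}$. Thus $H(M) = Z(M) \times \{c_0\}$. Since $a$ is a local parameter at $c_0$, the variety $H$ is smooth at every point $(z, c_0)$ with $z \in Z$ and $G(z) \neq 0$. By (1), these include all points of $H(M)$. Let $V \to H$ be a projective resolution of singularities which is an isomorphism over the smooth locus. Then $V(M) \to H(M)$ is bijective. So $V(M)$ is finite, and the closed points of $V$ whose residue field embeds into $M$ are precisely $\Spec L_1, \dotsc, \Spec L_t$.

Finally, suppose that $L$ does not embed into $M$. Choose $x \in R(L)$. By (3) there is a primitive element $\theta$ of $L/K$ such that $G$ does not vanish at $(x, \theta)$. Then $((x,\theta), c_0)$ is a smooth point of $H$ with residue field $L$, so $L$ belongs to $V$.

If $M = K$ and $\cE = \emptyset$, then $t = 1$ and $L_1 = K$, so $V(K)$ is a single point. A non-empty open subset of $\PP^1$ has infinitely many $K$-points, which gives the last assertion.
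\end{proof}

An existential sentence with parameters from $K$ says precisely that some $K$-variety, possibly reducible, has a point. The last corollary of Section 1 therefore takes the following form. The necessity of the condition is a known consequence of Hilbert's irreducibility theorem, compare \cite[Section 7]{GLL}; we include the argument.

\begin{corollary}
Let $\Sigma$ be a set of positive integers. There is a variety $V/K$ with
\[ V(L) \neq \emptyset \iff [L:K] \in \Sigma \]
for all finite extensions $L/K$ if and only if $\Sigma$ is a finite union of sets closed under addition.
\end{corollary}

\begin{proof}
If $\Sigma$ is such a union, take a disjoint union of varieties given by Theorem \ref{thm:main}.

For the converse, we show that $\Delta(V) = \{ [L:K] : V(L) \neq \emptyset \}$ is such a union for every $V$. After stratifying, we may assume that $V$ is smooth, connected and affine. Replacing $K$ by its algebraic closure in $K(V)$ divides all elements of $\Delta(V)$ by a fixed integer, so we may assume that $V$ is geometrically integral. The case of a point is trivial.

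Otherwise, let $d$ be the greatest common divisor of $\Delta(V)$. Choose finitely many closed points of $V$ whose degrees have greatest common divisor $d$. By Bertini's theorem in the form of \cite{KA}, a smooth projective compactification of $V$ contains a smooth, projective, geometrically integral curve through these points. This curve has divisors of every degree divisible by $d$. By the Riemann--Roch theorem, it has a morphism of degree $m$ to $\PP^1$ for every sufficiently large multiple $m$ of $d$. Hilbert's irreducibility theorem then gives infinitely many closed points of degree $m$ on the curve, and all but finitely many of them lie in $V$.

Thus $\Delta(V)$ contains $\{ m \in d\Z : m \geq m_0 \}$ for some $m_0 \geq 1$. It also contains all positive multiples of each of its elements. So it is the union of the former set with the finitely many sets $\{m, 2m, 3m, \dotsc\}$ for $m \in \Delta(V)$, $m < m_0$. Each of these sets is closed under addition.
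\end{proof}

\begin{thebibliography}{Poo09b}

\bibitem[ADF20]{ADF}
S.~Anscombe, P.~Dittmann and A.~Fehm, \emph{A $p$-adic analogue of Siegel's theorem on sums of squares}, Math. Nachr. \textbf{293} (2020), 1434--1451.

\bibitem[CTS21]{CTS}
J.-L.~Colliot-Th\'el\`ene and A.~N.~Skorobogatov, \emph{The Brauer--Grothendieck group}, Springer, 2021.

\bibitem[CV21]{CV}
B.~Creutz and B.~Viray, \emph{Quadratic points on intersections of two quadrics}, arXiv:2106.08560.

\bibitem[Dit18]{Dit}
P.~Dittmann, \emph{Irreducibility of polynomials over global fields is diophantine}, Compos. Math. \textbf{154} (2018), 761--772.

\bibitem[Eis05]{Eis}
K.~Eisentr\"ager, \emph{Integrality at a prime for global fields and the perfect closure of global fields of characteristic $p>2$}, J. Number Theory \textbf{114} (2005), 170--181.

\bibitem[GLL13]{GLL}
O.~Gabber, Q.~Liu and D.~Lorenzini, \emph{The index of an algebraic variety}, Invent. Math. \textbf{192} (2013), 567--626.

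\bibitem[Har96]{Har}
D.~Harari, \emph{Obstructions de Manin transcendantes}, Number theory (Paris, 1993--1994), London Math. Soc. Lecture Note Ser. 235, Cambridge Univ. Press, 1996, 75--87.

\bibitem[HTP26]{H10}
\emph{Hilbert's tenth problem over number fields}, preprint, arXiv:2612.08971.

\bibitem[Hu26]{Hu}
G.~Hu, \emph{Diophantine definitions of nonsplitting for central simple algebras over global fields}, arXiv:2611.10924.

\bibitem[KA79]{KA}
S.~L.~Kleiman and A.~B.~Altman, \emph{Bertini theorems for hypersurface sections containing a subscheme}, Comm. Algebra \textbf{7} (1979), 775--790.

\bibitem[Koc69]{Koc}
S.~Kochen, \emph{Integer valued rational functions over the $p$-adic numbers: a $p$-adic analogue of the theory of real fields}, Proc. Sympos. Pure Math. XII, Amer. Math. Soc., 1969, 57--73.

\bibitem[MR18]{MR}
B.~Mazur and K.~Rubin, \emph{Diophantine stability}, with an appendix by M.~Larsen, Amer. J. Math. \textbf{140} (2018), 571--616; arXiv:1503.04642.

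\bibitem[Pie82]{Pie}
R.~S.~Pierce, \emph{Associative algebras}, Graduate Texts in Mathematics 88, Springer, 1982.

\bibitem[Poo09a]{Poo1}
B.~Poonen, \emph{Characterizing integers among rational numbers with a universal-existential formula}, Amer. J. Math. \textbf{131} (2009), 675--682.

\bibitem[Poo09b]{Poo2}
B.~Poonen, \emph{Existence of rational points on smooth projective varieties}, J. Eur. Math. Soc. \textbf{11} (2009), 529--543.

\bibitem[PV26]{PV}
H.~Pasten and X.~Vidaux, \emph{On Hilbert's tenth problem for number fields}, arXiv:2611.24748.

\bibitem[Vir23]{Vir}
B.~Viray, \emph{Rational points on varieties and the Brauer--Manin obstruction}, arXiv:2303.17796.

\end{thebibliography}

\end{document}
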